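\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{{\bf On the diffusion exponent in a log-correlated potential\\ and nonuniversality}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Brownian particle in a logarithmically correlated Gaussian potential of strength $\gamma$ on $\R^d$ was predicted to travel distance $R$ in time $R^z$, with $z=2+\gamma^2/d$. This formula is known to be exact for $d=2$, and correct to leading order for all $d$. We prove that it is false in every dimension $d\ge3$: for the scale invariant field and small $\gamma$,
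$$z=2+\frac{\gamma^2}{d}+\kappa_d\gamma^6+O\big(\gamma^8\log^4(1/\gamma)\big),\qquad \kappa_d>0 .$$
The exponent is not universal either, since bounded perturbations of the covariance bring it arbitrarily close to $2+\gamma^2/2$. We also prove that the Landau--Lifshitz--Matheron formula for lognormal media fails at weak disorder, for all $d\ge3$ and all covariances that are mixtures of Gaussians.
\end{abstract}

\section{Introduction}

A Brownian particle in a random potential with short range correlations diffuses normally. When the correlations are logarithmic, each length scale slows the particle by a constant factor, and the time needed to travel distance $R$ becomes $R^z$ with $z>2$. For a potential with covariance $-\gamma^2\log|x-y|$ on $\R^d$, Bouchaud, Comtet, Georges and Le Doussal \cite{BCGL} obtained
\begin{equation}\label{eq-pred}
z=2+\gamma^2/d
\end{equation}
by a renormalization group calculation, and suggested that there are no corrections of higher order; see \cite[Section 4.3.2.3]{BG} and \cite{CL}. An older conjecture, going back to Landau and Lifshitz \cite{LL} and Matheron \cite{Ma}, would imply \eqref{eq-pred}. It asserts that if $\varphi$ is a centered isotropic Gaussian field of variance $\sigma^2$, then the medium $e^\varphi$ has effective conductivity
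\begin{equation}\label{eq-LLM}
\bar a(\varphi)=\exp\big((\tfrac12-\tfrac1d)\sigma^2\big).
\end{equation}

The best rigorous results on \eqref{eq-pred} are due to Armstrong, Bou-Rabee and Kuusi \cite{ABK}. They construct the scaling limit of the particle at weak disorder, and show that \eqref{eq-pred} is exact for $d=2$ and holds up to an error of higher order for $d\ge3$. This leaves open whether it is exact for $d\ge3$. Formal calculations give reason for doubt. A three-loop calculation for the diffusion was carried out in \cite{DHP}, and a discrepancy of order $\sigma^6$ in \eqref{eq-LLM} was reported in \cite{AI,DDH,DW}. These calculations come without bounds on the remainder. For \eqref{eq-pred} this is a serious matter, because the variance of the potential diverges however small $\gamma$ is.

We show here that \eqref{eq-pred} is false for all $d\ge3$. Our tool is the separation of scales behind the \emph{$k$-coarse} fields of Ding and Zhang \cite{DZ}, with which Ding, Zeitouni and Zhang \cite{DZZ} showed that Watabiki's prediction for the Liouville heat kernel does not hold for all log-correlated fields.

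Fix $d\ge3$. A \emph{layer} is a centered stationary Gaussian field $g$ on $\R^d$ whose covariance is smooth and radial, vanishes for $|x|\ge1$, and equals $\log3$ at the origin. Let $g_j$, $j\in\Z$, be independent copies of $g(3^{-j}\,\cdot)$, with spectral measures $S_j$, and put
$$h_n=\sum_{j=0}^n g_j,\qquad S_*=\sum_{j\in\Z}S_j .$$
Then
\begin{equation}\label{eq-cov}
\E h_n(x)h_n(y)=\log_+\frac{3^n}{1+|x-y|}+O(1).
\end{equation}
We call the model \emph{scale invariant} if $S_*$ equals $\omega(d\xi):=|\mathbb S^{d-1}|^{-1}|\xi|^{-d}d\xi$, the spectral measure of the covariance $-\log|x-y|$. This is the case when $g$ has covariance $\int_{1/3}^1\rho(x/t)\,dt/t$, with $\rho$ smooth, radial, positive definite, supported in the unit ball, and $\rho(0)=1$.

The diffusion $dX_t=\gamma\nabla h_n(X_t)\,dt+\sqrt2\,dW_t$ has effective diffusivity
$$D_n=\bar a(\gamma h_n)\big/\E e^{\gamma h_n(0)} ,$$
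where the definition of $\bar a$ is recalled in Section~\ref{sec-energy}. Distance $3^n$ corresponds to time $3^{2n}/D_n$; this is the normalization in the scaling limit of \cite[Theorem A]{ABK}. The \emph{diffusion exponent} is therefore
\begin{equation}\label{eq-z}
z=2-\lim_{n\to\infty}\frac{\log D_n}{n\log 3}.
\end{equation}
For $\xi_1,\xi_2,\xi_3\in\R^d$ with Gram determinant $\Delta=\det(\xi_i\cdot\xi_j)$, set
\begin{equation}\label{eq-H}
H(\xi_1,\xi_2,\xi_3)=\frac{(\xi_1\cdot\xi_2)(\xi_1\cdot\xi_3)(\xi_2\cdot\xi_3)}{|\xi_1|^2|\xi_2|^2|\xi_3|^2}\cdot
\frac{\Delta}{|\xi_1+\xi_2|^2\,|\xi_1+\xi_3|^2\,|\xi_1+\xi_2+\xi_3|^2}.
\end{equation}
We can now state our main theorem.

\begin{theorem}\label{thm-main}
For every $d\ge3$ and every layer $g$ there is $\gamma_0>0$ such that, for $0<\gamma\le\gamma_0$, the limit \eqref{eq-z} exists and
\begin{equation}\label{eq-main}
z=2+\frac{\gamma^2}d+\kappa\gamma^6+O\big(\gamma^8\log^4(1/\gamma)\big),\qquad
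\kappa=\frac1{d\log3}\int H\,d(S_0\otimes S_*\otimes S_*).
\end{equation}
In the scale invariant case $\kappa=\kappa_d$ depends only on $d$, and $\kappa_d>0$. In particular, \eqref{eq-pred} then fails for all sufficiently small $\gamma>0$.
\end{theorem}

The $k$-coarse version of $h_n$ is $h_n^{(k)}=\sqrt k\sum_{0\le j\le n/k}g_{kj}$. It satisfies \eqref{eq-cov} with an error $O(k)$. Let $\underline z_k$ and $\overline z_k$ be the lower and upper limits of $2-\log D_n/(n\log3)$ for this field.

\begin{theorem}\label{thm-coarse}
There are $k_0=k_0(d)$ and $C=C(d,g)$ such that for all $\gamma>0$ and $k\ge k_0$,
$$2+\frac{\gamma^2}2-C\Big(\frac{\gamma}{\sqrt k}+\frac1k\Big)\le\underline z_k\le\overline z_k\le2+\frac{\gamma^2}2 .$$
\end{theorem}

One of the steps toward Theorem~\ref{thm-main} also settles \eqref{eq-LLM}.

\begin{theorem}\label{thm-LLM}
Let $\varphi$ be a continuous, centered, stationary and isotropic Gaussian field on $\R^d$, $d\ge3$, with variance $\sigma^2\le\sigma_0(d)^2$ and an absolutely continuous spectral measure $S$. Then
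\begin{equation}\label{eq-exp}
\Big|\log\bar a(\varphi)-\Big(\frac12-\frac1d\Big)\sigma^2+\frac1d\int H\,dS^{\otimes3}\Big|\le C(d)\,\sigma^8 .
\end{equation}
If the covariance is $\sigma^2\int e^{-\tau|x|^2/2}\nu(d\tau)$ for a probability measure $\nu$ on $(0,\infty)$, then the integral in \eqref{eq-exp} equals $c(\nu,d)\sigma^6$ with $c(\nu,d)>0$.
\end{theorem}

\begin{remark}
For each fixed small $\gamma$, Theorems~\ref{thm-main} and~\ref{thm-coarse} give fields whose covariances differ by a bounded amount and whose exponents differ. For every $\gamma>0$, Theorem~\ref{thm-coarse} gives a field violating \eqref{eq-pred}. (That theorem concerns effective diffusivities; we do not construct a scaling limit for the $k$-coarse field.) The last part of Theorem~\ref{thm-LLM} covers the Gaussian, exponential and Mat\'ern covariances. We claim no priority for the formal third order coefficient, which is the subject of \cite{AI,DDH,DHP,DW}. What is proved here is that it governs the true exponent, and that it has a strict sign in every dimension.
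\end{remark}

\noindent{\bf Heuristic.} Split the potential into a fine field and a coarse field. Suppose that, as in \cite{DZZ}, a long run of scales between the two is missing. Then the coarse field is almost constant on boxes in which the fine field has already averaged out, and $\log\bar a$ is almost additive. In the $k$-coarse field each layer is strong, and a percolation argument shows that it contributes only $O(1+\gamma\sqrt k)$ to $\log\bar a$, where \eqref{eq-LLM} would give order $\gamma^2k$. This is Theorem~\ref{thm-coarse}.

The field $h_n$ has no missing scales, but we can express it through fields that do. Mark nine blocks of scales just below the top one, each of length of order $\log(1/\gamma)$. The ninth order difference of $\log\bar a$ obtained by switching these blocks on and off is $\gamma^{9-o(1)}$. Every term of this difference but one belongs to a field with a gap. Hence, up to $O(\gamma^8)$, the contribution of the top layer does not depend on the layers below the nine blocks, and we may delete them. What remains has small variance, and Theorem~\ref{thm-LLM} applies.

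\medskip
\noindent{\bf Structure of the paper.} Section~\ref{sec-prelim} collects facts about energies of boxes. In Section~\ref{sec-fine} we homogenize the fine field, uniformly in the number of its layers, and deduce additivity across a gap. Section~\ref{sec-small} treats fields of small variance and proves Theorem~\ref{thm-LLM}. Theorems~\ref{thm-main} and~\ref{thm-coarse} are proved in Sections~\ref{sec-main} and~\ref{sec-coarse}.

\medskip
\noindent{\bf Notation convention.} Constants $c,C$ may change from line to line, and depend only on $d$ and the law of $g$ unless indicated otherwise. We write $\square_m=(0,3^m)^d$. A \emph{triadic cube} of level $m\in\Z$ is a translate of $\square_m$ by an element of $3^m\Z^d$. The average of $f$ over $U$ is $\av fU$, and $\avg$ denotes the average over a finite family. For matrices, $|\cdot|$ is the operator norm and $\le$ is the order of quadratic forms. Intervals of indices consist of integers.

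\section{Preliminaries}\label{sec-prelim}

We first recall the variational description of $\bar a$, and then record two deterministic estimates.

\subsection{Energies of a box}\label{sec-energy}

Say that a vector field on $\R^d$ has type $+$ if it is curl free, and type $-$ if it is divergence free, in the sense of distributions. For a positive continuous function $a$ and a bounded convex open set $U$, define symmetric matrices $A^\pm(U)=A^\pm(U;a)$ by
$$e\cdot A^\pm(U)e=\min\big\{\av{a^{\pm1}|e+F|^2}U:\ F\in L^2(\R^d;\R^d)\text{ of type }\pm,\ F=0\text{ off }U\big\}.$$
These are the usual Dirichlet and Neumann energies. Let $Y_U^\pm=e+F$ denote the minimizers. By the Euler--Lagrange equations, $aY_U^+$ is divergence free in $U$, $a^{-1}Y^-_U$ is a gradient in $U$, and $\av{a^{\pm1}Y_U^\pm}U=A^\pm(U)e$. If $V$ is a gradient in $U$ and $G$ is divergence free in $U$, then
\begin{equation}\label{eq-test}
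\av{V\cdot Y_U^-}U=e\cdot\av VU,\qquad \av{G\cdot Y_U^+}U=e\cdot\av GU .
\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-CS}
(e\cdot\av VU)^2\le(e\cdot A^-(U)e)\av{a|V|^2}U,\qquad (e\cdot\av GU)^2\le(e\cdot A^+(U)e)\av{a^{-1}|G|^2}U .
\end{equation}
Taking $V=Y_U^+$ gives
\begin{equation}\label{eq-dual}
A^+_{11}A^-_{11}\ge1,\qquad A^++A^-\ge2\,\Id .
\end{equation}
Both matrices are \emph{subadditive}: if $U$ is partitioned, up to a null set, into countably many convex sets $U_i$, then gluing minimizers shows that $|U|A^\pm(U)\le\sum_i|U_i|A^\pm(U_i)$.

Now let $a=e^\varphi$, with $\varphi$ as in Theorem~\ref{thm-LLM} but of any variance. Then $a$ is ergodic, and $a$ and $a^{-1}$ have all moments. We use the following standard facts from qualitative homogenization; see \cite{JKO}, and \cite{BFO} for correctors and flux correctors under moment conditions. There is a number $\bar a=\bar a(\varphi)>0$ such that
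\begin{equation}\label{eq-hom}
\lim_{m\to\infty}\E A^\pm(\square_m)=\bar a^{\pm1}\Id,\qquad
\bar a^{\pm1}|e|^2\le\E\big[a^{\pm1}|e+F|^2\big]
\end{equation}
for every stationary, mean zero field $F$ of type $\pm$ with all moments. By symmetry and subadditivity, for every cube $Q$ the matrix $\E A^\pm(Q)$ is scalar and at least $\bar a^{\pm1}\Id$.

If $\psi$ is another such field, independent of $\varphi$, we may use the minimizers for $\varphi$ as competitors for $\varphi+\psi$. Doing so for both signs yields
\begin{equation}\label{eq-add}
|\log\bar a(\varphi+\psi)-\log\bar a(\varphi)|\le\tfrac12\E\psi(0)^2 .
\end{equation}

\subsection{Two deterministic estimates}

Let $\mathsf E_i$ denote averaging over the triadic cubes of level $i$. The first estimate is a version of the div-curl bound of \cite{AK}.

\begin{lemma}\label{lem-divcurl}
Let $V$ be a gradient and $G$ be divergence free in $\square_m$, both square integrable, with $V\cdot G\ge0$. Let $Q_0$ be the central triadic subcube of level $m-1$. Then
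$$\av{V\cdot G}{Q_0}\le C(d)\sum_{i\le m}3^{-(m-i)/2}\av{|\mathsf E_iV|^2+|\mathsf E_iG|^2}{\square_m}.$$
\end{lemma}

\begin{proof}
By scaling take $m=0$. Call the sum $\Sigma^2$, and write $V=\nabla v$ with $v$ of mean zero. The multiscale Poincar\'e inequality \cite[Chapter 1]{AKM}, applied in each cube of level $i$, states that
$$\|v-\mathsf E_iv\|_{L^2}\le C\sum_{l\le i}3^l\|\mathsf E_lV\|_{L^2}.$$
The right side is at most $C3^{3i/4}\Sigma$. Let $\zeta\ge0$ be smooth, compactly supported in $\square_0$ and equal to $1$ on $Q_0$, and put $f=v\nabla\zeta$. Then $\|f\|_{L^2}\le C\Sigma$ and $\|f-\mathsf E_if\|_{L^2}\le C3^{3i/4}\Sigma$. Since $\|\mathsf E_iG\|_{L^2}\le3^{-i/4}\Sigma$,
$$\int\zeta\,V\cdot G=-\int f\cdot G=-\int\mathsf E_0f\cdot\mathsf E_0G-\sum_{i\le0}\int(\mathsf E_{i-1}f-\mathsf E_if)\cdot\mathsf E_{i-1}G\le C\Sigma^2 .\qedhere$$
\end{proof}

\begin{lemma}\label{lem-diff}
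Let $\psi_1,\dots,\psi_N$ be continuous functions, and put $\psi_T=\sum_{i\in T}\psi_i$. Then, with $C_N$ depending only on $N$,
$$\Big|\sum_{T\subset[1,N]}(-1)^{|T|}\log A^+_{11}(U;ae^{\psi_T})\Big|\le C_N\prod_{i=1}^N\sup_U|\psi_i| .$$
\end{lemma}

\begin{proof}
Work in $L^2(U;a\,dx/|U|)$. Let $P$ be the orthogonal projection onto the admissible fields $F$, and let $Y=Y_U^+$ for $e=e_1$. If $w$ is multiplication by $e^\psi-1$, then
$$A^+_{11}(U;ae^\psi)=(Y,Y)+(Y,wY)-\big(Y,wP(1+PwP)^{-1}PwY\big).$$
This expression is holomorphic in complex $\psi$ with $\sup|\psi|<1/10$, and there it differs from $(Y,Y)$ by at most $(Y,Y)/2$. By Cauchy's estimate, the mixed derivative of its logarithm at $\psi=0$ in the directions $\psi_1,\dots,\psi_N$ is at most $C_N\prod\sup|\psi_i|$, whatever $a$ is. The alternating sum is, up to sign, the integral over $t\in[0,1]^N$ of this derivative taken at $a\exp(\sum t_i\psi_i)$.
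\end{proof}

\section{The fine field}\label{sec-fine}

In this section we allow layers to be missing. For a finite set $I$ of nonnegative integers, put
$$\varphi_I=\gamma\sum_{j\in I}g_j,\qquad a_I=e^{\varphi_I},\qquad \bar a_I=\bar a(\varphi_I),\qquad\lambda(I)=\log\bar a_I .$$
By scaling, $\lambda(I)$ is invariant under shifts of $I$. We show that $a_I$ homogenizes at a rate that does not depend on $I$, and then that $\lambda$ is nearly additive across a gap.

\subsection{Homogenization, uniformly in the number of layers}

Fix $p=8d$, and define
$$\e_I(Q)=|\bar a_I^{-1}A^+(Q;a_I)-\Id|+|\bar a_IA^-(Q;a_I)-\Id|,\qquad\delta(I,m)=\|\e_I(\square_m)\|_{L^p(\P)} .$$

\begin{prop}\label{prop-fine}
There is $\gamma_0\in(0,1)$ such that for all $\gamma\le\gamma_0$, $n\in\Z$ and $I\subset[0,n]$,
\begin{align}
\delta(I,n+m)&\le C3^{-cm},&& m\ge0,\label{eq-rate}\\
\big\|\bar a_I^{-1}|A^+(\square_i;a_I)|+\bar a_I|A^-(\square_i;a_I)|\big\|_{L^p(\P)}&\le3^{1+(n-i)_+/8},&& i\in\Z.\label{eq-smallcubes}
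\end{align}
\end{prop}

The smallness of $\delta([0,n],n)$ is proved in \cite{ABK}, and our argument follows the scheme of \cite{AKM,AK,ABK}. We give it in full, since we need both missing layers and a rate uniform in $n$.

\begin{proof}
Let $\delta_0=\delta_0(d)\le1$ be chosen in Step 4. We prove by induction on $n$ the statement
\begin{equation}\tag{$\mathrm H_n$}
\delta(I',n')\le\delta_0\quad\text{for all }n'\le n\text{ and }I'\subset[0,n'] .
\end{equation}
It is trivial for $n<0$. Assume $(\mathrm H_n)$, fix $I\subset[0,n]$, and put $a=a_I/\bar a_I$, so that $a$ has effective conductivity $1$. Write $\e=\e_I$ and $\delta_m=\delta(I,m)$. In Steps 2 and 3 the constants depend only on $d$, and on $\ell$ where indicated.

\medskip\noindent{\bf Step 1.} We prove \eqref{eq-smallcubes}. For $i\ge n$ it follows from subadditivity and $\delta_n\le1$. For $i<n$, apply $(\mathrm H_n)$ to $I\cap[0,i]$, and restore the remaining layers, of which there are at most $n-i$. By independence and \eqref{eq-add}, each of them multiplies the bound by at most $3^{\gamma^2/2}\|\exp(\gamma\sup_{\square_0}|g|)\|_{L^p}$. This is at most $3^{1/8}$ for small $\gamma$.

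For $m\ge n$ and $i\le m$, let $\Lambda_i$ be the maximum of $|A^+(Q)|+|A^-(Q)|$ over the $3^{d(m-i)}$ triadic cubes $Q\subset\square_m$ of level $i$. By \eqref{eq-smallcubes} and the choice of $p$,
\begin{equation}\label{eq-Lambda}
\|\Lambda_i\|_{L^p}\le3^{1+(m-i)/4}.
\end{equation}

\medskip\noindent{\bf Step 2.} Put $w(Q)=A^+_{11}(Q)+A^-_{11}(Q)-2\in[0,\e(Q)]$ and $\mu_m=\E w(\square_m)$. The sequence $\mu_m$ is nonincreasing, and $0\le\E A^\pm(\square_m)-\Id\le\mu_m\Id$.

Let $n\le j\le m$, and set $Z^\pm=\avg_QA^\pm(Q)-\Id$, where $Q$ runs over the triadic subcubes of $\square_m$ of level $j$. By subadditivity and \eqref{eq-dual}, $-Z^\mp\le A^\pm(\square_m)-\Id\le Z^\pm$. The subcubes fall into $2^d$ classes, within each of which the matrices are independent. The Marcinkiewicz--Zygmund inequality therefore gives
\begin{equation}\label{eq-fluct}
\delta_m\le C\mu_j+C3^{-d(m-j)/2}\delta_j,\qquad\text{and in particular}\quad\delta_m\le C\delta_j .
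\end{equation}

\medskip\noindent{\bf Step 3.} We show that for $\ell\ge1$ and $m\ge n+\ell$,
\begin{equation}\label{eq-mean}
\mu_m\le C(\mu_{m-\ell}-\mu_m)+C_\ell\,\delta_{m-\ell}^2+C3^{-\ell/4}\delta_{m-\ell}.
\end{equation}
Take $e=e_1$ and $V_Q=a^{-1}Y_Q^--Y_Q^+$. In $Q$, the field $V_Q$ is a gradient and $aV_Q$ is divergence free. Moreover,
$$\av{a|V_Q|^2}Q=w(Q),\qquad|\av{V_Q}Q|+|\av{aV_Q}Q|\le\e(Q).$$
Let $V=V_{\square_m}$. For $Q\subset\square_m$, \eqref{eq-test} gives $\av{aV\cdot V_Q}Q=e\cdot\av{V-aV}Q$. The average of this quantity over the subcubes $Q$ of level $i$ is its value for $Q=\square_m$, namely $w(\square_m)$. Hence
$$\tau_i:=\avg_Q\av{a|V-V_Q|^2}Q=\avg_Qw(Q)-w(\square_m),\qquad\E\tau_i=\mu_i-\mu_m .$$

Put $s_i=\av{|\mathsf E_iV|^2+|\mathsf E_i(aV)|^2}{\square_m}$. For $i<m-\ell$, \eqref{eq-CS} gives $s_i\le\Lambda_iw(\square_m)$. So by \eqref{eq-Lambda} and \eqref{eq-fluct},
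$$\E s_i\le C3^{(m-i)/4}\delta_{m-\ell}.$$
For $m-\ell\le i\le m$, apply \eqref{eq-CS} to $V-V_Q$ to get $s_i\le2\avg_Q\e(Q)^2+2\Lambda_i\tau_i$. Since $\Lambda_i\le2+\max_Q\e(Q)$ and $\tau_i\le\max_Q\e(Q)$,
$$\E s_i\le4(\mu_{m-\ell}-\mu_m)+C_\ell\,\delta_{m-\ell}^2 .$$
Finally, with $Q_0$ the central subcube,
$$\mu_m\le\E w(Q_0)\le2\E\av{a|V|^2}{Q_0}+2\cdot3^d\,\E\tau_{m-1}.$$
Lemma~\ref{lem-divcurl} with $G=aV$ now gives \eqref{eq-mean}.

\medskip\noindent{\bf Step 4.} Let $j\ge n$. Since $\mu_j\le\delta_j$, one of the values $m=j+\ell,j+2\ell,\dots,j+\ell^2$ satisfies $\mu_{m-\ell}-\mu_m\le\delta_j/\ell$. Apply \eqref{eq-mean} at this value, and then \eqref{eq-fluct}. With $r=\ell^2+\ell$, we obtain
$$\delta_{j+r}\le\big(C/\ell+C3^{-\ell/4}+C_\ell\,\delta_j\big)\delta_j .$$
Choose $\ell$ large and then $\delta_0$ small, so that $\delta_j\le\delta_0$ implies $\delta_{j+r}\le\delta_j/2$. Together with \eqref{eq-fluct}, this proves \eqref{eq-rate}.

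It remains to deduce $(\mathrm H_{n+1})$. Let $I\subset[0,n+1]$ and $I'=I\cap[0,n+1-r]$. What we have proved, with $n+1-r$ in place of $n$, gives $\delta(I',n+1)\le\delta_0/2$. Put $Z=r+\sum_{j\in I\setminus I'}\sup_{\square_{n+1}}|g_j|$. This variable is independent of $a_{I'}$ and has Gaussian tails, uniformly in $n$. By \eqref{eq-add}, on the cube $\square_{n+1}$ we have $\e_I\le e^{\gamma Z}\e_{I'}+2(e^{\gamma Z}-1)$. Thus $\delta(I,n+1)\le\delta_0/2+C\gamma$, which is at most $\delta_0$ for small $\gamma$.
\end{proof}

\subsection{Additivity across a gap}

\begin{lemma}\label{lem-gap}
Let $\gamma\le\gamma_0$ and $m\ge m_0(d)$. If $I\subset[0,n]$ and $J\subset[n+4m,N]$, where $N-n\le3^m$, then
$$|\lambda(I\cup J)-\lambda(I)-\lambda(J)|\le C3^{-cm}.$$
\end{lemma}

\begin{proof}
We may assume that $J\ne\emptyset$. It suffices to show, for each sign, that
\begin{equation}\label{eq-gapgoal}
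\bar a_{I\cup J}^{\pm1}\le(1+C3^{-cm})\,\bar a_I^{\pm1}\bar a_J^{\pm1}.
\end{equation}
Use the standard triangulation of $\R^d$ that cuts each triadic cube of level $n+m$ into $d!$ simplices. Decompose such a simplex $T$ into maximal triadic cubes. Those of level $i$ fill a fraction at most $C3^{i-n-m}$ of $T$. Applying \eqref{eq-rate} for $i\ge n+m/2$, and \eqref{eq-smallcubes} for smaller $i$, we get by subadditivity
\begin{equation}\label{eq-simplex}
\E A^\pm(T;a_I)\le(1+C3^{-cm})\,\bar a_I^{\pm1}\Id .
\end{equation}

Next we build a competitor for the coarse field that is constant on simplices. Put $Q=\square_{N+m}$ and $\rho=3^{n+2m}$. Let $Q'$ and $Q''$ be obtained by moving each face of $Q$ outward by $3\rho$ and $6\rho$. Let $\mathcal G$ be the event that $|\nabla\varphi_J|\le3^{-n-3m}$ on $Q''$. It holds if $3^j|\nabla g_j|\le3^m/2$ on $Q''$ for all $j\in J$. A union bound gives
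$$\P(\mathcal G^c)\le C3^m3^{d(N-n)}e^{-c9^m}\le Ce^{-c'9^m}.$$

On $\mathcal G$, let $Y$ be the minimizer for $A^\pm_{11}(Q;a_J)$, extended by $e_1$ outside $Q$. Let $Y_\rho$ be its convolution with a smooth probability density at scale $\rho$, supported in the ball of radius $\rho$. There is a field $\tilde Y$ of type $\pm$, constant on each simplex $T$, such that
$$|\tilde Y-Y_\rho|\le C3^{n+m}\sup_T|\nabla Y_\rho|\quad\text{on }T .$$
For the sign $+$, interpolate the potential of $Y_\rho$ at the vertices. For the sign $-$, take on $T$ the constant vector having the same fluxes through the faces as $Y_\rho$; it exists because these fluxes sum to zero. In both cases $\tilde Y=e_1$ off $Q'$. Also $|\tilde Y|\le|Y|*\eta$, for a kernel $\eta\ge0$ of mass at most $1+C3^{-m}$ supported in the ball of radius $2\rho$.

Let $b$ be the function equal on each simplex to the maximum of $a_J^{\pm1}$ there. By Jensen's inequality and the definition of $\mathcal G$,
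$$\int_{Q'}b|\tilde Y|^2\le(1+C3^{-m})\Big(|Q|A^\pm_{11}(Q;a_J)+\int_{Q''\setminus Q}a_J^{\pm1}\Big).$$
On $\mathcal G^c$, put $\tilde Y=e_1$. By \eqref{eq-add}, $\E a_J^{\pm1}\le3^{|J|}\bar a_J^{\pm1}$ and $\|b(x)\|_{L^2(\P)}\le C^{|J|}\bar a_J^{\pm1}$. Moreover $|Q''\setminus Q|\le C3^{n+m-N}|Q|$ and $|J|\le N-n-4m+1\le3^m$. Using \eqref{eq-rate} for $J$, we conclude that
\begin{equation}\label{eq-coarsecomp}
\E\av{b|\tilde Y|^2}{Q'}\le(1+C3^{-cm})\,\bar a_J^{\pm1}.
\end{equation}

In each simplex $T\subset Q'$, replace the constant $\tilde Y$ by the corresponding minimizer for $A^\pm(T;a_I)$. The result is a competitor for $A_{11}^\pm(Q';a_Ia_J)$. Since $a_I$ is independent of $(b,\tilde Y)$, the bounds \eqref{eq-simplex} and \eqref{eq-coarsecomp} give \eqref{eq-gapgoal}.
\end{proof}

\section{Fields of small variance}\label{sec-small}

Here we prove Theorem~\ref{thm-LLM}. Subsection~\ref{sec-remainder} reduces \eqref{eq-exp} to a finite computation, which is done in Subsection~\ref{sec-algebra}. The sign is determined in Subsection~\ref{sec-sign}. Constants in this section depend only on $d$.

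We first bound $H$. For each $v\in\{\xi_1,\xi_2,\xi_3,\xi_1+\xi_2+\xi_3\}$, the triple $(\xi_1+\xi_2,\xi_1+\xi_3,v)$ has Gram determinant $\Delta$. Hence, by Hadamard's inequality,
\begin{equation}\label{eq-Hbound}
|H|\le\min\Big\{1,\ \frac{\min_i|\xi_i|^2}{|\xi_1+\xi_2+\xi_3|^2}\Big\}.
\end{equation}

\subsection{The remainder}\label{sec-remainder}

Put $\Gamma(q)=q\otimes q/|q|^2$ and $\Gamma(0)=0$. Let $\mathcal P$ be the operator with multiplier $\Gamma$ on square integrable stationary fields, defined by the spectral theorem for translations. It is the orthogonal projection onto mean zero fields of type $+$, and its kernel consists of the fields of type $-$. Letting it act on columns, define matrix fields
$$M_0=\Id,\qquad M_n=-\sum_{j=1}^n\mathcal P\Big(\frac{\varphi^j}{j!}M_{n-j}\Big),\qquad G_n=\sum_{j=0}^n\frac{\varphi^j}{j!}M_{n-j}.$$
Then $\mathcal PG_n=0$. Translations preserve each Wiener chaos, and hence so does $\mathcal P$. Thus $M_n$ lies in the chaoses of order at most $n$, on which all $L^q$ norms are equivalent by hypercontractivity. By induction, $\|M_n\|_{L^q}\le C_{n,q}\sigma^n$ for all $q<\infty$.

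Put $M=\sum_{n\le7}M_ne_1$ and $G=\sum_{n\le7}G_ne_1$, so that $\|aM-G\|_{L^4}\le C\sigma^8$. By isotropy $\sum_{n\le7}\E G_n=\alpha\,\Id$ for a number $\alpha=1+O(\sigma)$, and by orthogonality $\E[M\cdot G]=\alpha$. Now \eqref{eq-hom} gives
$$\bar a\le\E[a|M|^2]=\alpha+O(\sigma^8),\qquad\alpha^2/\bar a\le\E[a^{-1}|G|^2]=\alpha+O(\sigma^8).$$
Therefore $\bar a=\alpha+O(\sigma^8)$.

For a finite labeled family $\cS$ of vectors with sum $q_\cS$, define $\mathsf M(\emptyset)=\Id$ and
\begin{equation}\label{eq-kernel}
\mathsf M(\cS)=-\Gamma(q_\cS)\sum_{\cS'\subsetneq\cS}\mathsf M(\cS'),\qquad\mathsf G(\cS)=\sum_{\cS'\subset\cS}\mathsf M(\cS').
\end{equation}
Then $\mathsf G/n!$ is the symmetric Fourier kernel of the $n$-linear expression $G_n$. By Wick's formula, $\E G_n=0$ for odd $n$, and
$$\E G_{2r}=\frac1{2^rr!}\int\mathsf G(\xi_1,-\xi_1,\dots,\xi_r,-\xi_r)\,dS^{\otimes r}.$$
To justify this, replace $\Gamma$ by smooth compactly supported multipliers, for which $\mathcal P$ is an ordinary convolution, and let them tend to $\Gamma$ boundedly and pointwise. The left side converges by the spectral theorem and hypercontractivity, and the right side by dominated convergence.

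Let $t_1,t_2,t_3$ be commuting variables with $t_i^2=0$, and put
$$\mathcal A=\sum_{I\subset\{1,2,3\}}\mathsf G(\pm\xi_i:i\in I)\prod_{i\in I}t_i .$$
Let $L_r$ be the coefficient of $t_1\cdots t_r$ in $\tr\log\mathcal A$. Expanding the logarithms in $\tr\log(\alpha\,\Id)$ and $\tr\log\mathcal A$, and comparing terms, we get
\begin{equation}\label{eq-cumulant}
d\log\bar a=\sum_{r=1}^3\frac1{2^rr!}\int L_r\,dS^{\otimes r}+O(\sigma^8).
\end{equation}
Since $S$ has a density and $d\ge3$, we may assume that $\xi_1,\xi_2,\xi_3$ are linearly independent.

\subsection{The first three coefficients}\label{sec-algebra}

Write $\sum_\pm$ for the sum over the eight substitutions $\xi_i\to\pm\xi_i$. A subscript such as $\pm\xi_3$ restricts the substitutions to the vectors shown.

\begin{lemma}\label{lem-algebra}
We have $L_1=d-2$, $L_2=0$, and
$$L_3=-2\sum_\pm\big(H(\xi_1,\xi_2,\xi_3)+H(\xi_2,\xi_3,\xi_1)+H(\xi_3,\xi_1,\xi_2)\big).$$
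\end{lemma}

Since $S$ is even, the lemma and \eqref{eq-cumulant} give \eqref{eq-exp}.

\begin{proof}
Throughout, $\{i,j,l\}=\{1,2,3\}$. Put $K=\xi_1+\xi_2+\xi_3$ and
\begin{gather*}
b_i=|\xi_i|^2,\quad x_i=\xi_j\cdot\xi_l,\quad P_i=|\xi_j+\xi_l|^2,\quad P_i^-=|\xi_j-\xi_l|^2,\quad\Pi=b_1b_2b_3,\\
u_i=x_j+x_l,\quad y_i=x_i/P_i,\quad\eta_i=\xi_i/b_i,\quad f_i=\eta_j+\eta_l,\quad r=\sum_iu_iy_if_i .
\end{gather*}
We shall use that $\Pi|f_i|^2=b_iP_i$ and $\Pi|f_j-f_l|^2=b_iP_i^-$.

\medskip\noindent{\bf Step 1.} We solve the recursion \eqref{eq-kernel}. Attach to the six vectors $\xi=\pm\xi_i$ commuting variables $\zeta_\xi$ with $\zeta_\xi^2=0$, and identify $t_i$ with $\zeta_{\xi_i}\zeta_{-\xi_i}$. Put
$$\phi(v)=\sum_\xi\zeta_\xi e^{\mathrm i\xi\cdot v},\qquad\mathcal M(v)=\sum_\cS\mathsf M(\cS)\prod_{\xi\in\cS}\zeta_\xi e^{\mathrm i\xi\cdot v}.$$
Then $\mathcal A$ is the constant Fourier mode of $e^\phi\mathcal M$. By \eqref{eq-kernel}, $\operatorname{div}(e^\phi\mathcal M)=0$, that is, $\operatorname{div}\mathcal M+\nabla\phi\cdot\mathcal M=0$. Also by \eqref{eq-kernel}, we can write
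$$\mathcal M=\Id+\sum_q\Big(\prod_{i:\,\epsilon_i\ne0}\zeta_{\epsilon_i\xi_i}\Big)e^{\mathrm iq\cdot v}\,q\otimes\chi_q .$$
Here $q=\sum\epsilon_i\xi_i\neq0$ with $\epsilon_i\in\{0,\pm1\}$, and the vector $\chi_q$ is a polynomial in those $t_i$ for which $\epsilon_i=0$. Up to permutations and sign changes, the equation for $\mathcal M$ reads
\begin{align*}
b_1\chi_{\xi_1}&=-\xi_1+t_2\sum_{\pm\xi_2}(b_2+x_3)\chi_{\xi_1+\xi_2}+t_3\sum_{\pm\xi_3}(b_3+x_2)\chi_{\xi_1+\xi_3},\\
P_3\chi_{\xi_1+\xi_2}&=-x_3(\chi_{\xi_1}+\chi_{\xi_2})\big|_{t_1=t_2=0}+t_3\sum_{\pm\xi_3}(\xi_3\cdot K)\chi_K,\\
|K|^2\chi_K&=-\sum_lu_l\,\chi_{\xi_i+\xi_j}\big|_{t=0}.
\end{align*}
At $t=0$ we get $\chi_{\xi_i}=-\eta_i$, $\chi_{\xi_i+\xi_j}=y_lf_l$ and $\chi_K=-r/|K|^2$. The coefficient of $t_3$ in $\chi_{\xi_1+\xi_2}$ is then
\begin{equation}\label{eq-chi}
\sum_{\pm\xi_3}\Big(\frac{\xi_3\cdot K}{P_3}\chi_K-\frac{b_3+x_2}{b_1}y_3y_2f_2-\frac{b_3+x_1}{b_2}y_3y_1f_1\Big).
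\end{equation}

Taking the constant mode gives $\mathcal A=\prod_i(1+t_i)\,\mathcal D$, where $\mathcal D=\Id+\sum_q(\prod_{\epsilon_i\ne0}t_i)\,q\otimes\chi_q$. Substituting the equation for $\chi_{\xi_i}$,
$$\mathcal D=\Id-2\sum_it_i\,\xi_i\otimes\eta_i+\sum_lt_it_j\sum_{\pm\xi_i,\pm\xi_j}(P_l-x_l)f_l\otimes\chi_{\xi_i+\xi_j}+t_1t_2t_3\sum_\pm K\otimes\chi_K .$$
Hence $L_1=d-2$, and $b_1b_2L_2=\sum_{\pm\xi_1,\pm\xi_2}(b_1+b_2+x_3)x_3-4x_3^2=0$.

With subscripts denoting coefficients of $\mathcal D$,
$$L_3=\tr\mathcal D_{123}-\sum_l\tr(\mathcal D_{ij}\mathcal D_l)+2\tr(\mathcal D_1\mathcal D_2\mathcal D_3).$$
From $\xi_l\cdot K=b_l+u_l=|K|^2-P_l-u_l$ we find
$$K+\sum_l(\xi_l\cdot K)(1-y_l)f_l=r+|K|^2\sum_l(\eta_l-y_lf_l).$$
Together with \eqref{eq-chi}, this gives $L_3=\sum_\pm\Phi$, where
\begin{align*}
\Phi={}&-\frac{|r|^2}{|K|^2}-r\cdot\sum_l(\eta_l-y_lf_l)-\sum_{(i,j,l)}\frac{(P_l-x_l)(b_l+x_j)}{b_i}\,y_jy_l\,f_j\cdot f_l\\
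&+\sum_l(P_l-x_l)y_l\frac{(f_l\cdot\xi_l)^2}{b_l}-\frac{2x_1x_2x_3}\Pi ,
\end{align*}
and $(i,j,l)$ runs over all six permutations.

\medskip\noindent{\bf Step 2.} We simplify the three middle terms of $\Pi\Phi$. Put $C_i=x_jx_l-b_ix_i$ and $B_i=(b_j+x_l)(b_l+x_j)$. Then
$$\Pi f_2\cdot f_3=B_1-C_1=\tfrac12(b_2P_2+b_3P_3-b_1P_1^-).$$
So the terms containing $y_2y_3$ add up to
$$-(P_1^-+2B_1/b_1)\,y_2y_3\,\Pi f_2\cdot f_3=P_1^-C_1y_2y_3-\frac{B_1}{b_1}(b_2x_2y_3+b_3x_3y_2).$$
Treat the other two pairs in the same way. Then collect the terms that contain $y_3$ but neither $y_1$ nor $y_2$, and discard those that are odd under $\xi_3\to-\xi_3$. What remains is
$$y_3\Big[\frac{(b_1+b_2+x_3)(b_1x_1+b_2x_2)^2}{b_1b_2}-u_3(b_1x_1+b_2x_2)-\frac{(b_2+x_3)b_2x_2^2}{b_1}-\frac{(b_1+x_3)b_1x_1^2}{b_2}\Big].$$
The bracket equals $x_1x_2P_3$, so this is $x_1x_2x_3$. The same holds for $y_1$ and $y_2$. Therefore
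$$\Pi L_3=\sum_\pm\Psi,\qquad\Psi=-\frac{\Pi|r|^2}{|K|^2}+\sum_iP_i^-C_iy_jy_l+x_1x_2x_3 .$$

\medskip\noindent{\bf Step 3.} It remains to show that $\Psi=-2\Delta|K|^{-2}\sum_ix_iy_jy_l$. Put $W=\sum_ib_iu_ix_i$. The identity $|\sum w_if_i|^2=(\sum w_i)(\sum w_i|f_i|^2)-\sum_iw_jw_l|f_j-f_l|^2$ gives
$$\Pi|r|^2=W\sum_lu_ly_l-\sum_ib_iP_i^-u_ju_ly_jy_l .$$
Our claim is thus equivalent to
\begin{equation}\label{eq-last}
\sum_iE_iy_jy_l=W\sum_lu_ly_l-|K|^2x_1x_2x_3,\qquad E_i:=P_i^-(b_iu_ju_l+|K|^2C_i)+2x_i\Delta .
\end{equation}
Recall that $\Delta=\Pi+2x_1x_2x_3-\sum b_ix_i^2$, and define
$$X_{ij}=(b_j+b_l)x_jx_l-2x_ix_l^2+b_ix_i(x_i+x_j-x_l-b_l).$$
Expanding both sides verifies the two quartic identities
$$E_i=P_jX_{ij}+P_lX_{il},\qquad x_jX_{ij}+x_iX_{ji}=Wu_l-x_ix_j(b_l+2x_l)P_l .$$
By the first, the left side of \eqref{eq-last} is $\sum_ly_l(x_jX_{ij}+x_iX_{ji})$. By the second, and because $\sum_l(b_l+2x_l)=|K|^2$, this equals the right side.
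\end{proof}

\subsection{The sign}\label{sec-sign}

The function $H$ takes both signs. The next lemma shows that its Gaussian averages do not. By \eqref{eq-Hbound} and Fubini's theorem, it completes the proof of Theorem~\ref{thm-LLM}. The shift of dimension and the exponential parameters with which the proof begins are familiar from the evaluation of Feynman integrals; compare \cite{DHP}.

\begin{lemma}\label{lem-sign}
Let $\xi_1,\xi_2,\xi_3$ be independent centered Gaussian vectors in $\R^d$, $d\ge3$, with covariances $\tau_i\Id$, $\tau_i>0$. Then $\E H(\xi_1,\xi_2,\xi_3)>0$.
\end{lemma}

\begin{proof}
{\bf Step 1.} In the notation above, $H=\Delta\,x_1x_2x_3/(b_1b_2b_3P_2P_3|K|^2)$. The Gram matrix has the Wishart density, proportional to $\Delta^{(d-4)/2}\exp(-\sum b_i/2\tau_i)$. So the factor $\Delta$ in $H$ can be absorbed by passing to dimension $n=d+2\ge5$.

Write each of the six denominators $v$ using $1/v=\frac12\int_0^\infty e^{-sv/2}ds$. All integrals converge absolutely, since $|H|\le1$. It therefore suffices to prove, for fixed $\theta_1,\theta_2,\theta_3,\beta_2,\beta_3>0$, that
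\begin{equation}\label{eq-alpha}
\int_0^\infty d\alpha\int_{(\R^n)^3}x_1x_2x_3\exp\Big(-\frac12\sum_{i,j}Q_{ij}\,\xi_i\cdot\xi_j\Big)d\xi>0,
\end{equation}
where
$$Q=\operatorname{diag}(\theta_1,\theta_2,\theta_3)+\beta_2(1,1,0)^{\otimes2}+\beta_3(1,0,1)^{\otimes2}+\alpha\mathbf 1^{\otimes2},\qquad\mathbf 1=(1,1,1).$$
Put $\Sigma=Q^{-1}$. By Wick's formula, the inner integral is a positive constant times $(\det Q)^{-n/2}F$, with
$$F=\Sigma_{11}\Sigma_{22}\Sigma_{33}+(n+1)\big(\Sigma_{11}\Sigma_{23}^2+\Sigma_{22}\Sigma_{13}^2+\Sigma_{33}\Sigma_{12}^2\big)+(n^2+3n+4)\Sigma_{12}\Sigma_{13}\Sigma_{23}.$$
Let $\Sigma^0$ be the value of $\Sigma$ at $\alpha=0$. Put $v=\mathbf 1\cdot\Sigma^0\mathbf 1$, $w=\Sigma^0\mathbf 1/\sqrt v$ and $u=\alpha v/(1+\alpha v)$. Then $\Sigma=\Sigma^0-u\,w\otimes w$, and $(\det Q)^{-n/2}d\alpha$ is proportional to $(1-u)^{n/2-2}du$ on $(0,1)$. Let $\mathbf E$ denote the expectation under this law of $u$. We must show that $\mathbf EF>0$.

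\medskip\noindent{\bf Step 2.} The off-diagonal entries of $\Sigma$ are given by
\begin{gather*}
\Sigma_{12}\det Q=-\alpha(\theta_3+\beta_2)-\beta_2(\theta_3+\beta_3),\qquad
\Sigma_{13}\det Q=-\alpha(\theta_2+\beta_3)-\beta_3(\theta_2+\beta_2),\\
\Sigma_{23}\det Q=\beta_2\beta_3-\alpha\theta_1 .
\end{gather*}
Thus $\Sigma_{12},\Sigma_{13}<0$ for all $u$, while $\Sigma_{23}^0>0$. At $u=1$ all three entries are negative; call them $-c_{12},-c_{13},-c_{23}$. It follows that $\Sigma_{23}\ge-uc_{23}$ and $w_2w_3\ge c_{23}$.

At $u=1$ the rows of $\Sigma$ sum to zero. Hence $\Sigma_{ii}=c_{ij}+c_{il}+(1-u)w_i^2$, and so
$$\Sigma_{11}\Sigma_{22}\Sigma_{33}\ge8c_{12}c_{13}c_{23},\qquad\sqrt{\Sigma_{22}\Sigma_{33}}\ge c_{23}+(1-u)w_2w_3\ge(2-u)c_{23}.$$
Using $\Sigma_{22}\Sigma_{13}^2+\Sigma_{33}\Sigma_{12}^2\ge2\sqrt{\Sigma_{22}\Sigma_{33}}\,\Sigma_{12}\Sigma_{13}$, we arrive at
$$F\ge8c_{12}c_{13}c_{23}+c_{23}\,\Sigma_{12}\Sigma_{13}\,R(u),\qquad R(u)=4(n+1)-(n+2)(n+3)u .$$
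The first three moments of $u$ are $\frac2n$, $\frac8{n(n+2)}$ and $\frac{48}{n(n+2)(n+4)}$. Therefore, for $n\ge5$,
$$\mathbf ER=2n-6-\frac{12}n>0,\qquad\mathbf E[uR]=-\frac{16}n,\qquad\mathbf E[u^2R]=-\frac{16}n\Big(1+\frac2{n+2}-\frac3{n+4}\Big)\ge-\frac{16}n .$$

Now $\Sigma_{12}\Sigma_{13}=(|\Sigma_{12}^0|+uw_1w_2)(|\Sigma_{13}^0|+uw_1w_3)$, and $w_1w_2$ and $w_1w_3$ have the same sign. If they are negative, both $\Sigma_{12}\Sigma_{13}$ and $R$ decrease in $u$, so that $\mathbf E[\Sigma_{12}\Sigma_{13}R]\ge\mathbf E[\Sigma_{12}\Sigma_{13}]\,\mathbf ER\ge0$. Otherwise $\Sigma_{12}\Sigma_{13}$ is a polynomial in $u$ of degree at most two, with nonnegative coefficients that sum to $c_{12}c_{13}$. Then $\mathbf E[\Sigma_{12}\Sigma_{13}R]\ge-\frac{16}nc_{12}c_{13}$. In both cases
$$\mathbf EF\ge(8-16/n)\,c_{12}c_{13}c_{23}>0,$$
which proves \eqref{eq-alpha}.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

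Put $\lambda_n=\lambda([0,n-1])$. Then $\log D_{n-1}=\lambda_n-\frac12\gamma^2n\log3$, so that
\begin{equation}\label{eq-zlambda}
z=2+\frac{\gamma^2}2-\lim_{n\to\infty}\frac{\lambda_n}{n\log3}.
\end{equation}
We show in turn that the limit exists, that it can be computed from $O(\log(1/\gamma))$ layers, and that it has the stated expansion.

\medskip\noindent{\bf Step 1.} Given $n_1,n_2\ge1$, take $m=m_0+\lceil\log_3(n_1+n_2)\rceil$. From $[0,n_1+n_2-1]$ delete the indices in $[n_1,n_1+4m-1]$. By \eqref{eq-add}, Lemma~\ref{lem-gap} and shift invariance,
$$|\lambda_{n_1+n_2}-\lambda_{n_1}-\lambda_{n_2}|\le C\log(n_1+n_2).$$
Fekete's lemma remains valid with an increasing error $f(n_1+n_2)$ satisfying $\sum f(n)/n^2<\infty$; see \cite{dBE}. Hence $\lambda_n/n$ converges.

\medskip\noindent{\bf Step 2.} Now take $m=\lceil C_0\log(1/\gamma)\rceil$, with $C_0$ so large that the errors in \eqref{eq-rate} and Lemma~\ref{lem-gap} are $O(\gamma^8)$. We claim that
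\begin{equation}\label{eq-local}
\lambda_{n+1}-\lambda_n=\lambda_{36m+1}-\lambda_{36m}+O(\gamma^8),\qquad\text{uniformly in }n\ge36m .
\end{equation}
Divide $[n-36m,n-1]$ into nine consecutive blocks $B_1,\dots,B_9$ of length $4m$, and put $B_T=\bigcup_{i\in T}B_i$. By \eqref{eq-rate}, \eqref{eq-dual} and the inequality $\log x\le x-1$, every $I\subset[0,n]$ satisfies
$$\lambda(I)=\E\log A^+_{11}(\square_{n+m};a_I)+O(\gamma^8).$$
For $j\ge n-36m$ we have $\E\sup_{\square_{n+m}}|g_j|\le C\sqrt m$, and hence $\E\sup_{\square_{n+m}}|\varphi_{B_i}|\le C\gamma m^{3/2}$. Apply Lemma~\ref{lem-diff} with the independent fields $\psi_i=-\varphi_{B_i}$. For every $I\subset[0,n]$ containing the nine blocks, we get
$$\sum_{T\subset[1,9]}(-1)^{|T|}\lambda(I\setminus B_T)=O\big(\gamma^8+(\gamma m^{3/2})^9\big)=O(\gamma^8).$$

Write $\partial\lambda(I)=\lambda(I)-\lambda(I\setminus\{n\})$, and let $I$ be either $[0,n]$ or $[n-36m,n]$. For $T\ne\emptyset$, let $J_T$ be the part of $I$ lying above the highest block of $B_T$. It is the same for the two choices of $I$. Lemma~\ref{lem-gap}, applied with and without the layer $n$, gives $\partial\lambda(I\setminus B_T)=\partial\lambda(J_T)+O(\gamma^8)$. Consequently, for both choices,
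$$\partial\lambda(I)=-\sum_{T\ne\emptyset}(-1)^{|T|}\partial\lambda(J_T)+O(\gamma^8).$$
By shift invariance, this proves \eqref{eq-local}.

\medskip\noindent{\bf Step 3.} Put $\Theta(i,j,l)=\int H\,d(S_i\otimes S_j\otimes S_l)$. Since $H$ is homogeneous of degree zero, $\Theta$ is invariant under a common shift of its indices. The measure $S_0$ has a bounded density and a finite second moment. As $d\ge3$, it follows that
$$\sup_v\int|\xi+v|^{-2}S_j(d\xi)\le C9^j,\qquad\int|\xi|^2S_j(d\xi)\le C9^{-j}.$$
So \eqref{eq-Hbound} gives
\begin{equation}\label{eq-decay}
\int|H|\,d(S_i\otimes S_j\otimes S_l)\le C\,9^{-(\max(i,j,l)-\min(i,j,l))}.
\end{equation}
In particular, the integral defining $\kappa$ converges absolutely.

Apply \eqref{eq-exp} to $\gamma h_{36m}$ and $\gamma h_{36m-1}$, which have variance $O(\gamma^2m)$. The two integrals differ by $\gamma^6$ times the sum of $\Theta$ over the triples in $[0,36m]^3$ whose maximum is $36m$. These triples represent exactly once each shift class with $\max-\min\le36m$. By \eqref{eq-decay}, and increasing $C_0$ if necessary,
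$$\lambda_{36m+1}-\lambda_{36m}=\Big(\frac12-\frac1d\Big)\gamma^2\log3-\frac{\gamma^6}d\sum_{j,l\in\Z}\Theta(0,j,l)+O(\gamma^8m^4).$$
Combined with \eqref{eq-local} and \eqref{eq-zlambda}, this is \eqref{eq-main}.

\medskip\noindent{\bf Step 4.} Suppose that $S_*=\omega$. This measure is invariant under rotations and dilations, so $\int H(\xi_1,\cdot,\cdot)\,d\omega^{\otimes2}$ does not depend on $\xi_1\ne0$. We may thus replace the probability measure $S_0/\log3$ by the standard Gaussian law. With $N_\tau$ the centered Gaussian law of covariance $\tau\Id$, we have $\omega=\int_0^\infty N_\tau\,d\tau/(2\tau)$. Hence
$$\kappa=\frac1{4d}\int_0^\infty\!\!\int_0^\infty\Big(\int H\,d(N_1\otimes N_\tau\otimes N_{\tau'})\Big)\frac{d\tau\,d\tau'}{\tau\tau'} .$$
This depends only on $d$, and is positive by Lemma~\ref{lem-sign}. \qed

\section{Slow boxes and the proof of Theorem \ref{thm-coarse}}\label{sec-coarse}

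Let $\varphi=\gamma\sqrt k\sum_{j=0}^Ng_{kj}$ and $a=e^\varphi$. Since $\E a=3^{\gamma^2k(N+1)/2}$, it suffices to find $M=M(d,g)$ such that, for $k\ge k_0$ and all $N$,
\begin{equation}\label{eq-coarse}
1\le\bar a(\varphi)\le2\big(36\,e^{M\gamma\sqrt k}\big)^{N+1}.
\end{equation}

The lower bound is planar duality. Restrict $a$ to a square in a coordinate plane. Rotating vectors by a right angle exchanges the two types of planar fields, and $a^{-1}$ has the same law as $a$. So the planar energies satisfy $\E A_{11}^+=\E A_{11}^-$, and both are at least $1$ by \eqref{eq-dual}. The energy $A^+_{11}(\square_m)$ is at least the average of the planar energies of the slices of $\square_m$ parallel to $e_1$ and $e_2$. Hence $\bar a\ge1$.

For the upper bound we adapt the slow boxes and discrete paths of \cite{DZ,DZZ}. Put $L=3^k$. A \emph{$j$-box} is a half-open triadic cube of side $L^j$. For a box $B$, let $B^*$ be the closed concentric cube with three times its side. Define the closed sets
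$$O_j=\{x:\ g_{ki}(x)\le M\text{ for all }0\le i\le j\}.$$

\begin{defn}[Slow boxes]
A $j$-box $B$ is \emph{slow} if every rectifiable path in $B^*$ from $B$ to $\partial B^*$ has length at least $(L/6)^j$ inside $O_j$.
\end{defn}

Whether a $j$-box $B$ is slow depends only on the layers $g_0,g_k,\dots,g_{kj}$ in $B^*$. Thus these events are independent for boxes whose positions are congruent modulo $4$.

\begin{lemma}\label{lem-peierls}
There are $q\in(0,1/4)$ and $R_0$, depending only on $d$, with the following property. Suppose that a $j$-box is slow with probability at least $1-2q$. Let $R\ge R_0$ be a power of $3$, and let $Q$ be a cube of side at most $3RL^j$. Then, with probability at least $1-q$, every path in $Q$ whose endpoints are at $\ell^\infty$-distance at least $RL^j$ has length at least $(R/6)(L/6)^j$ inside $O_j$.
\end{lemma}

\begin{proof}
Let $B_1$ be the $j$-box containing the starting point. Follow the path until it hits $\partial B_1^*$, let $B_2$ be the box containing the hitting point, and continue. Consecutive boxes are at lattice distance at most $2$. Keep the boxes whose crossing is completed, and erase loops. For large $R$ this leaves a sequence of at least $R/3$ distinct boxes, with steps of size at most $2$, which are crossed during disjoint time intervals. If half of the first $R/3$ boxes are slow, the path has the required length.

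Among any $R/6$ boxes, at least $4^{-d}R/6$ are congruent modulo $4$. So the probability that some such sequence has fewer than half of its boxes slow is at most
$$(4R)^d\,(2\cdot5^d)^{R/3}\,(2q)^{4^{-d}R/6}.$$
For small $q$ this tends to zero as $R\to\infty$.
\end{proof}

Choose $k_0$ with $3^{k_0}\ge R_0$, and $M$ with $\P(\sup_{\square_1}g>M)\le q$. By scaling, for every $j$-box $B$ we have $g_{kj}\le M$ on $B^*$ with probability at least $1-q$. For $j=0$ this already makes $B$ slow. For $j\ge1$ it implies $O_{j-1}\cap B^*\subset O_j$, and we can apply Lemma~\ref{lem-peierls} to the $(j-1)$-boxes, with $R=L$ and $Q=B^*$. By induction, every box is slow with probability at least $1-2q$.

Now apply the lemma with $j=N$ and $Q=(0,RL^N)^d$. Let $v(x)$ be the infimum of the length inside $O_N$ over paths in $\overline Q$ from the face $\{x_1=0\}$ to $x$. Then $v$ is Lipschitz and $|\nabla v|\le\mathbf 1_{O_N}$ almost everywhere. Hence
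$$\av{a|\nabla v|^2}Q\le e^{M\gamma\sqrt k(N+1)}.$$
With probability at least $1-q$ we have $v\ge6^{-N-1}RL^N$ on the opposite face, and then $\av{\partial_1v}Q\ge6^{-N-1}$. By \eqref{eq-CS},
$$\E A^-_{11}(Q)\ge(1-q)\big(36\,e^{M\gamma\sqrt k}\big)^{-N-1}.$$
Letting $R\to\infty$ and using \eqref{eq-hom} gives the upper bound in \eqref{eq-coarse}. \qed

\end{document}
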